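\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.25cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathsf D}
\newcommand{\B}{\mathsf B}
\newcommand{\W}{\mathsf W}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Quasicrystals and chaos among positive solutions\\ of the scalar field equation in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of the problem}

Let $n\ge2$ and $2<q<2^*$, where $2^*=\frac{2n}{n-2}$ for $n\ge3$ and $2^*=\infty$ for $n=2$. We ask which spatial structures occur among bounded positive solutions of
\begin{equation}\label{eq:main}
-\Delta u+u=u^{q-1}\qquad\mbox{in }\R^n.
\end{equation}
The description of the entire solutions of this equation is discussed as a general problem in \cite{We,LNN}.

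A positive decaying solution is radial and unique up to translation \cite{GNN,Kw}. Dancer \cite{Da} found solutions periodic in one variable and decaying in the others; see \cite{WY} for a classification when $n=2$, $q=4$. Malchiodi \cite{Ma} joined three half-lines of spikes. Lerman, Naryshkin and Nazarov \cite{LNN} obtained many periodic structures by minimization and reflection, and Nazarov and Shcheglova \cite{NSh} carried this method over to the fractional Laplacian. These last constructions need a lattice of periods. In particular, the solutions called quasi-periodic in \cite{NSh} are complex-valued and have periodic modulus.

Quasi-periodic solutions of related equations have been found by small divisor techniques. They are partially localized \cite{PV}, or of small amplitude with frequencies outside a resonant set \cite{Wa}. Small planar quasipatterns are known for the Swift--Hohenberg equation \cite{BIS}. Chaotic families of spikes are classical when a periodic coefficient holds each spike in place \cite{CR}, but (\ref{eq:main}) has no such coefficient.

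We prove the following for all $n\ge2$ and $q\in(2,2^*)$.
\begin{itemize}
\item {\bf Quasicrystals with any frequency module and any point group occur} (Theorem \ref{t:quasi}). Every dense finitely generated subgroup of $\R^n$ is the frequency module of a positive solution, quasi-periodic in the sense of Besicovitch. Its diffraction pattern can be made invariant under any finite orthogonal group preserving the module. This includes fivefold and icosahedral symmetry. No Diophantine condition is imposed.
\item {\bf The equation is universal} (Theorem \ref{t:univ}). There is $h_0>0$ such that every free ergodic probability preserving action of $\R^n$ with entropy less than $h_0$ is isomorphic to the action of translations on positive solutions, with a suitable invariant measure. In particular, the set of positive solutions has positive entropy per unit volume.
\end{itemize}
To our knowledge, neither a positive quasicrystal with non-crystallographic symmetry nor positivity of this entropy was known for (\ref{eq:main}). We treat the local equation only; the fractional case of \cite{NSh} is not covered.

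Our solutions consist of chains of spikes along an infinite balanced network. Chains come from \cite{Ma}. Finite networks, with vertices replaced by small subnetworks, were used by Ao, Musso, Pacard and Wei \cite{AMPW} to construct sign-changing solutions. An infinite network presents a new difficulty. The number of spikes on an edge is an integer, so every edge carries a rounding error. The network responds to these errors as an elastic body, through an operator which need not be bounded in $\ell_\infty$. Thus even very small errors can accumulate and destroy the configuration.

The main step is the Rounding Theorem: the integers can be chosen so that the nonlinear balance equations hold exactly and all displacements stay bounded. Rounding in stages goes back to Beck and Fiala \cite{BF}, and discrete choices were used in \cite{TZ} to control the drift of solitons in time. The idea of attaching a solution to each point of a free action is due to Weiss \cite{Ws}, who did this for entire functions.

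Section \ref{S:basic} collects known facts and introduces networks. In Section \ref{S:chains} we reduce (\ref{eq:main}) to a discrete system, which is solved in Section \ref{S:round}. Section \ref{S:sol} contains the main theorems. Two longer proofs are placed in the Appendix.
\medskip

We use the following notation. $B_r(x)$ is a ball, and its center is omitted when it is fixed. We write $\hat a=a/|a|$. The norm in $\ell_p$ is $\|\cdot\|_p$, and $\|\cdot\|_{p,S}$ is the norm of the restriction to $S$. A {\it rigid motion} is an affine vector field with skew-symmetric gradient. We fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

The letter $L$ denotes a large parameter. Positive constants $C$ (large) and $\gamma$ (small) do not depend on $L$ and may change from line to line. Their dependence on $n$, $q$ and the number of labels (see Section \ref{S:chains}) is suppressed.

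\section{Basic notions}\label{S:basic}

\subsection{The ground state}

Let $Q$ be the positive radial decaying solution of (\ref{eq:main}), and let $K=K(|x|)$ be the decaying fundamental solution of $-\Delta+1$. It is known \cite{GNN,Kw,NT} that the kernel of $-\Delta+1-(q-1)Q^{q-2}$ in $L_2$ is spanned by the first derivatives of $Q$, and that
$$
Q\asymp(1+|x|)^{\frac{1-n}2}e^{-|x|},\qquad |\nabla^jQ|\le C(j)Q.
$$
The radial equation gives $Q=\alpha K+O(e^{-(1+\gamma)|x|})$ at infinity, together with derivatives, for some $\alpha>0$. We put
$$
\Psi(x)=\zeta(|x|)\nabla Q(x),\qquad \psi(d)=\frac{K'(d)}{K'(L)},\qquad F(z)=\psi(|z|)\,\hat z.
$$
For $d=L+O(1)$ we have $\psi\asymp1$ and $\psi'/\psi=-1+O(L^{-1})$, and every derivative of $\psi$ is bounded.

\subsection{Equivariant constructions}\label{ss:equiv}

Let $G\subset O(n)$ be a finite group. Suppose that the group of motions $\Gamma=\R^n\rtimes G$ has a free Borel action on a standard Borel space $\Theta$. A set or a function $X_\theta$ in $\R^n$ is {\it equivariant} if it is a Borel function of $\theta$ and $X_{\mathfrak g\theta}=\mathfrak gX_\theta$ for $\mathfrak g\in\Gamma$. We use two facts.

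\begin{enumerate}
\item (\cite{Ke}, \cite[Section 2]{Sl1}.) There is a Borel set $\Sigma_0\subset\Theta$ such that, for every $\theta$, the points $\mathfrak g(0)$ with $\mathfrak g^{-1}\theta\in\Sigma_0$ have mutual distances at least $1$, and the closed unit balls around them cover $\R^n$.
\item (\cite[Section 4]{KST}.) A Borel graph with degrees at most $d$ has a Borel maximal independent set and a Borel proper coloring in $d+1$ colors.
\end{enumerate}

Each point in the first statement carries a frame $\mathfrak g$ and a tag $\mathfrak g^{-1}\theta$. Different points have different tags, and we fix a Borel linear order on the tags. Every choice made below is of one of two kinds. Maximal separated subsets and colorings are supplied by the second statement. The other choices concern a bounded region and a countable list of candidates. We make them in the frame of a nearby point, selected by its tag, and take the first suitable candidate. Thus all our constructions are equivariant.

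We also need two theorems of ergodic theory. The entropy of an action of $\R^n$ means the entropy of its restriction to $\Z^n$.

\begin{lemma}[Katok \cite{Ka}; see also {\cite[Theorem 4.3]{Sl2}}]\label{l:Katok}
Let $\R^n$ act freely and ergodically on a standard probability space $(\Theta,\mathbb P)$, preserving $\mathbb P$, and let $\Lambda>0$. After removal of an invariant null set, there are a Borel set $\Sigma$ meeting every orbit and a free action $S$ of $\Z^n$ on $\Sigma$, whose orbits are the traces of the $\R^n$-orbits, such that
$$
S^k\theta=\varrho(k,\theta)\,\theta,\qquad \varrho(k,\theta)\in\R^n,\qquad \Lambda|k|\le|\varrho(k,\theta)|\le2\Lambda|k|.
$$
On $B_{\Lambda/2}\cdot\Sigma$ the measure $\mathbb P$ is the product of Lebesgue measure and a finite $S$-invariant ergodic measure.
\end{lemma}

\begin{lemma}[Krieger's theorem for $\Z^n$; see \cite{DP}]\label{l:Krieger}
A free ergodic probability preserving action of $\Z^n$ with entropy less than $\log2$ has a generating partition into two sets.
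\end{lemma}

\subsection{Networks}

Consider a triangulation of $\R^n$ with vertex set $V$. Let $E$ be a set of segments with ends in $V$ which contains all edges of the triangulation. We orient these segments and call them edges. For $e=(v,w)\in E$ and $h:V\to\R^n$ put
$$
a_e=w-v,\qquad \D_eh=h_w-h_v,\qquad \B_eh=\hat a_e\cdot\D_eh.
$$
The adjoint of $\D$ is $\D^*$. Weights $c_e>0$ make $(V,E)$ a {\it network} if the following holds.

\begin{enumerate}
\item Edges meet only at common ends.
\item The weights are {\it balanced}: $\D^*(ca)=0$.
\item Every vertex $v$ has a {\it ring}. This means that the vectors $c_{vw}(w-v)$ can be numbered cyclically as $f_1,\dots,f_k$, and there are points $y_i$ and positive multiples $T_i$ of $y_{i+1}-y_i$, such that
$$
f_i+T_i-T_{i-1}=0.
$$
The angles between $f_i$, $T_i$ and $-T_{i-1}$ lie in $(\frac\pi3,\pi)$. The sides $[y_i,y_{i+1}]$ and the rays $y_i+\R_+f_i$ meet only at common ends.
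\end{enumerate}
We require all this uniformly. Lengths, weights, $|T_i|$ and volumes of simplices are bounded above and below, and the $y_i$ are bounded. Angles stay away from the excluded values, and disjoint pieces stay a fixed distance apart. Notice that a ring can be dilated without changing $T_i$.

\begin{lemma}\label{l:net}
For every free Borel action of $\Gamma$ there is an equivariant network whose constants depend only on $n$.
\end{lemma}

The proof is given in the Appendix. From now on we work with this network.

Let $Ih$ be the piecewise affine interpolant of $h$. On a simplex, the symmetric part of $\nabla Ih$ is a linear function of the values of $\B h$ on its edges. Hence the Poincar\'e, Sobolev and Korn inequalities carry over to functions on $V$, with radii of balls changed by $O(1)$. For instance,
\begin{equation}\label{eq:Korn}
\|\D h\|_2\le C\|\B h\|_2\qquad\mbox{for finitely supported }h.
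\end{equation}
This remains true after a uniformly small displacement of the vertices.

In distances such as $|e-e'|$, an edge stands for its midpoint. We put
$$
(\W g)(e)=\sum_{e'}\exp\bigl(-\gamma|e-e'|^{1/2}\bigr)\,g(e').
$$

\section{Chains of spikes}\label{S:chains}

A set of points $Z=\{z_i\}$, called spikes, is {\it admissible} if it meets every ball of radius $CL^{20}$, and each distance $|z_i-z_j|$ is either $L+O(1)$ or at least $(1+\gamma)L$. In the first case we call the pair a {\it bond} and write $i\sim j$. Put $Q_i=Q(\cdot-z_i)$ and $\Psi_i=\Psi(\cdot-z_i)$.

The next lemma is a form of the Lyapunov--Schmidt reduction that keeps track of both force and torque. It is proved in the Appendix.

\begin{lemma}[on the interaction of spikes]\label{l:LS}
For large $L$, one can assign to every admissible $Z$, compatibly with Euclidean motions, a function $u$ and a bounded family $\lambda_i\in\R^n$ such that
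\begin{equation}\label{eq:LS}
-\Delta u+u-u^{q-1}=\sum_i\lambda_i\cdot\Psi_i,\qquad
\Bigl|u-\sum_iQ_i\Bigr|+\Bigl|\nabla u-\sum_i\nabla Q_i\Bigr|\le e^{-\gamma L}\sum_iQ_i.
\end{equation}
There are linear functionals $P_{ij}=-P_{ji}$ on rigid motions $\sigma$, vanishing for $|z_i-z_j|>CL^{20}$, and a constant $C_L>0$ such that
\begin{equation}\label{eq:P}
\sum_jP_{ij}(\sigma)=C_L\int(\lambda_i\cdot\Psi_i)(\sigma\cdot\nabla u)\,dx,\qquad
P_{ij}(\sigma)=\mathbf 1_{i\sim j}\,F(z_j-z_i)\cdot\sigma(z_i)+\widetilde P_{ij}(\sigma).
\end{equation}
As a functional of $(\sigma(z_i),\nabla\sigma)$, the error $\widetilde P_{ij}$ is $O(e^{-\gamma L})$ together with its first three derivatives with respect to displacements of $Z$ in $\ell_\infty$. If two admissible sets coincide in $B_{dL^{20}}(z_i)$, $d\ge C$, then their errors $\widetilde P_{ij}$ differ by at most $e^{-\gamma L-d}$.
\end{lemma}

Give every vertex a {\it label} $l_v$ from a fixed finite set of positive integers, and dilate its ring to perimeter $l_v$. Put
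$$
\eps=L^{-19},\qquad \eta=L^{-1/3},\qquad \varkappa_e=c_e/|a_e|.
$$
Our unknowns are $\xi:V\to\R^n$ and $m:E\to\Z$. The first moves the vertex $v$ to $v^\xi=v+\eps\xi_v$, so the edge vectors become $b=a+\eps\D\xi$. The second changes the number of spikes on each edge.

\begin{lemma}[on the discrete system]\label{l:red}
Let $L$ be large. To every pair with $\|\xi\|_\infty,\|m\|_\infty\le L$ one can assign an admissible set $Z(\xi,m)$ and a function $N(\xi,m):E\to\R$ with the following properties.

{\rm1.} The bonds form a cycle of length $(l_v+o(1))L^{10}$ within distance $CL^{10}$ of each point $L^{20}v$. These cycles are joined by chains of length $\asymp L^{20}$ along the edges.

{\rm2.} If $\tau=\B\xi-m+N(\xi,m)$ satisfies
\begin{equation}\label{eq:bal}
\D^*\bigl[\varkappa\tau\,(a+\eps\D\xi)-L^{-1}c\,\D\xi\bigr]=0,
\end{equation}
then the function $u$ associated with $Z(\xi,m)$ solves {\rm(\ref{eq:main})}.

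{\rm3.} We have $|N(0,0)|\le1$. The difference $\delta N=N(\xi+h,m+\mu)-N(\xi,m)$ satisfies
\begin{equation}\label{eq:N}
|\delta N|\le\eta\W(|\D h|+|\mu|),\qquad |\delta N-N'\D h|\le\eta\W(|\D h|^2+|\mu|),
\end{equation}
where $N'=N'(\xi,m)$ is a linear operator with $|N'g|\le\eta\W|g|$.
\end{lemma}

Notice that (\ref{eq:bal}) is equivalent to $\D^*(tb)=0$ with $t=c-L\eps\varkappa\tau$.
\medskip

{\bf Proof.} For the moment we allow $\|\xi\|_\infty,\|m\|_\infty\le L^{10}$.

{\it Step 1. All spikes but one in each ring are balanced.} Denote the vertices of the given rings by $y^0_{v,i}$. Put spikes at
$$
L^{20}v^\xi+L^{10}y_{v,i},\qquad\mbox{where}\quad |y_{v,i}-y^0_{v,i}|\le L^{-7},\quad y_{v,1}=y^0_{v,1}.
$$
The spike with $i=1$ is called {\it fixed}. Join these spikes by chains along the sides of the rings and along the edges. The numbers of bonds in these chains are, respectively,
$$
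\Bigl\lfloor\frac{L^{10}|y^0_{v,i+1}-y^0_{v,i}|}{\psi^{-1}(|T_i|)}\Bigr\rfloor
\qquad\mbox{and}\qquad n_e+m_e,\quad n_e=\Bigl\lfloor\frac{L^{20}|a_e|}{\psi^{-1}(c_e|a_e|)}\Bigr\rfloor.
$$
At every spike that is not fixed we want
\begin{equation}\label{eq:spike}
\sum_{j\sim i}F(z_j-z_i)+g_i=0,\qquad g_i=\sum_j\widetilde P_{ij},
\end{equation}
where $\widetilde P_{ij}$ is restricted to translations and regarded as a vector.

First treat $g$ as an independent variable with $\|g\|_\infty\le e^{-\gamma L/2}$, where $\gamma$ comes from Lemma \ref{l:LS}. Consider a chain with $k$ bonds whose ends differ by the vector $z$. If $f$ is the value of $F$ on its first bond, the first equation in (\ref{eq:spike}) says that the values on the other bonds are $f$ minus partial sums of $g$. The sum of their images under $F^{-1}$ must be $z$. This determines $f=F(z/k)+O(L^C\|g\|_\infty)$ and hence the inner spikes. The resulting set is admissible, because the angles at the junctions exceed $\frac\pi3$ uniformly.

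Let $\Phi(y,g)$ be the left-hand side of the first equation in (\ref{eq:spike}) at the free vertices of the rings. By the choice of the numbers of bonds, $\Phi(y^0,g)=O(L^{-8})$. Also $\partial_y\Phi=\mathcal H+O(L^{-5})$, where $\mathcal H$ is the contribution of the sides at $y=y^0$, $g=0$. It has one block for each ring. Up to sign, the quadratic form of a block is
$$
\sum_i\alpha_i|h_{i+1}-h_i|^2-L\sum_i\alpha_i'\bigl(\hat T_i\cdot(h_{i+1}-h_i)\bigr)^2,\qquad h_1=0,\quad \alpha_i,\alpha_i'\asymp1.
$$
The first sum is positive definite. The linear forms in the second sum are uniformly independent, since consecutive sides are not parallel. Therefore every eigenvalue of the second sum relative to the first is either zero or at least $\gamma$. It follows that $\|\mathcal H^{-1}\|\le C$.

Consequently the map
\begin{equation}\label{eq:fix}
(y,g)\mapsto\Bigl(y-\mathcal H^{-1}\Phi(y,g),\ \sum_j\widetilde P_{ij}\Bigr)
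\end{equation}
preserves its domain and is a $\frac12$-contraction in the norm $\max\{\|y\|_\infty,e^{\gamma L/4}\|g\|_\infty\}$. Its fixed point defines $Z(\xi,m)$. The matrix $\int\Psi_i\otimes\nabla u$ is close to a positive multiple of the identity. So (\ref{eq:P}) and (\ref{eq:spike}) give $\lambda_i=0$ at all spikes except the fixed ones.

{\it Step 2. The forces on the fixed spikes.} Assign to $v$ the spikes of its ring and the inner spikes of the edges starting at $v$. Write $v(i)$ for the vertex to which $z_i$ is assigned. For finitely supported $h:V\to\R^n$ define the rigid motions
$$
\sigma_v(x)=h_v+\Omega_v(L^{-20}x-v^\xi).
$$
Here $\Omega_v$ is the skew part of $\nabla Ih$ on a chosen simplex at $v^\xi$ of the displaced triangulation.

The jump of $\nabla Ih$ across a face with normal $\nu$ has the form $z\otimes\nu$, so it is determined by its symmetric part. Follow a chosen path of simplices from $v$ to a nearby vertex $w$. We obtain $\sigma_v-\sigma_w$ as a linear combination of nearby quantities $b_e\cdot\D_eh$, with coefficients smooth in $b$. Thus
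\begin{equation}\label{eq:work}
\sum_i\sum_jP_{ij}(\sigma_{v(i)})=\sum_{\{i,j\}}P_{ij}(\sigma_{v(i)}-\sigma_{v(j)})=-\sum_et_e\,b_e\cdot\D_eh
\end{equation}
with coefficients $t_e$, which we specify as follows.

Let the chain of $e=(v,w)$ join $y_{v,i}$ to $y_{w,j}$, and put
$$
b_e'=b_e+L^{-10}(y_{w,j}-y_{v,i}),\qquad \psi_e=\psi\Bigl(\frac{L^{20}|b'_e|}{n_e+m_e}\Bigr).
$$
If $g$ and $\widetilde P$ are omitted, this chain is straight. It contributes $\psi_e\hat b'_e\cdot(\sigma_v-\sigma_w)$ to (\ref{eq:work}), evaluated at any point of the chain. If we also omit $L^{-10}y$, the contribution is $-\psi_e\hat b_e\cdot\D_eh$. We keep this term as it stands and expand the rest along the paths of simplices. This gives
\begin{equation}\label{eq:t}
t_e=\psi_e/|b_e|+L^{-10}t'_e+t''_e.
\end{equation}
Here $t'_e$ is a function of the nearby $b$, $y$, $\psi$, bounded with its derivatives, and $t''_e$ collects the terms containing $g$ or $\widetilde P$.

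Suppose that $\D^*(tb)=0$. Then (\ref{eq:work}) vanishes. Taking $h$ supported at one vertex and using (\ref{eq:P}), we get $|\lambda_i|\le CL^{-10}\|\lambda\|_\infty$ for every fixed spike. Hence $\lambda=0$. We define $N$ by
$$
t=c-L\eps\varkappa\,(\B\xi-m+N),
$$
and the first two statements follow.

{\it Step 3. Estimates of $N$.} Omitting $g$ and $\widetilde P$ changes $y$ and $t$ by $O(e^{-\gamma L})$, together with three derivatives in $\xi$. After this omission $m$ may be taken real. For fixed $y$, the $k$-th derivatives of $\psi_e$ in $(\xi,m)$ are $O((L\eps)^k)$, and
$$
d\psi_e=-L\eps c_e(\B_e\,d\xi-dm_e)+O(\eps)\,\|(d\xi,dm)\|_\infty.
$$
Differentiating $\Phi=0$ shows that the first derivative of $y$ is $O(L\eps)$, and the next two are $O(L^4\eps^2)$. Also $t-c=O(L^{-9})$ at $\xi=0$, $m=0$. Thus (\ref{eq:t}) gives, in the $\ell_\infty$-norms,
\begin{equation}\label{eq:N0}
\|N(0,0)\|\le CL^9,\qquad \|\partial_\xi^kN\|\le\frac CL\quad(k=1,2,3),\qquad \|N(\xi,m+\mu)-N(\xi,m)\|\le\frac CL\|\mu\|.
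\end{equation}

Next, let two pairs $(\xi,m)$ coincide in $B_d(e)$. Denote by $\Delta(r)$ the norm of the difference of the corresponding fixed points of (\ref{eq:fix}), restricted to $B_r(e)$. Let $k\ge C$ and $r+k\le d-C$. Apply the first map to the second fixed point inside $B_{r+k}(e)$, continued by the first fixed point outside. The contraction property and the last statement of Lemma \ref{l:LS} give
$$
\Delta(r)\le\tfrac12\Delta(r+k)+Ce^{-k}.
$$
Iterating with $k=\sqrt d$, we see that the two values of $N_e$ differ by at most $L^Ce^{-\gamma\sqrt d}$.

If a function on a unit cube is $O(s)$, $s\le1$, and has bounded third derivatives, then its first and second derivatives are $O(s^{1/3})$. Apply this to the increment of $N_e$ in $\xi_v$, as a function of $\xi_v$ and $\xi_w$. Taking a weighted geometric mean with (\ref{eq:N0}), we obtain, with a smaller $\gamma$,
$$
|\partial_{\xi_v}N_e|+|\partial_{\xi_v}\partial_{\xi_w}N_e|\le CL^{-1/2}\exp\bigl(-\gamma|v-e|^{1/2}\bigr).
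$$
The roles of $v$ and $w$ can be exchanged. The effect of changing one $m_{e'}$ by $1$ is bounded in the same way. Adding a constant to $\xi$ does not change $N$. So in Taylor's formula we may subtract from $h$ its value at an end of $e$, and write the result as a sum of $\D h$ along a shortest path. This gives (\ref{eq:N}).

Finally, start from $m=0$ and repeatedly replace $m$ by the nearest integer function to $N(0,m)$. By (\ref{eq:N0}), after boundedly many steps we reach $m^0$ with $\|m^0\|_\infty\le CL^9$ and $|N(0,m^0)-m^0|\le1$. It remains to replace $Z(\xi,m)$ by $Z(\xi,m^0+m)$ and $N(\xi,m)$ by $N(\xi,m^0+m)-m^0$. \hfill$\square$

\section{Rounding Theorem}\label{S:round}

We begin with the linearized system. Put $\mathbb A_0g=\varkappa a\,(\hat a\cdot g)$ for $g:E\to\R^n$. Let $\mathbb A$ be any linear operator such that $|(\mathbb A-\mathbb A_0)g|\le C\eta\W|g|$. Throughout this section $R\ge C$.

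\begin{lemma}[on the far field]\label{l:lin}
There is $p\in(1,2)$, with $\beta:=\frac12\bigl(\frac np-\frac n2\bigr)<\frac12$, such that for large $L$ the equation $\D^*(\mathbb A\D h-g)=0$ has a solution operator $\D h=\Pi g$ of norm at most $C$ in $\ell_2$ and in $\ell_p$. Moreover,
\begin{gather}
\|\Pi g\|_{2,B_{2R}^c}\le CR^{-2\beta}\|g\|_p+C\eta\|g\|_2\qquad\mbox{if }\operatorname{supp}g\subset B_R,\label{eq:L1}\\
\sum_{e'}(1+|e-e'|)^{2\beta}\,|\Pi(e',e)|^2\le C,\label{eq:L2}\\
\sum_{e\in B_R}\ \sum_{e'\notin B_{2R}}|\Pi(e',e)|^2\le C.\label{eq:L3}
\end{gather}
\end{lemma}

{\bf Proof.} First let $\mathbb A=\mathbb A_0$. We work in the $\ell_2$-closure of the fields $\D h$ with finitely supported $h$. By (\ref{eq:Korn}), the equation has a bounded self-adjoint solution operator $\Pi_0$. For a scalar function $\chi$ and $e=(v,w)$ we have
\begin{equation}\label{eq:id}
\B_eh\;\B_e(\chi^2h)=|\B_e(\chi h)|^2-|\D_e\chi|^2(\hat a_e\cdot h_v)(\hat a_e\cdot h_w).
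\end{equation}
Test the equation with $\chi^2(h-\mathrm{const})$, where $\chi$ is a cutoff function, and use (\ref{eq:Korn}) and the Sobolev--Poincar\'e inequality. Denoting the mean over $B_r$ by $[\,\cdot\,]_r$, we get
$$
\bigl[|\nabla Ih|^2\bigr]_r\le C\bigl[|\nabla Ih|^{\frac{2n}{n+2}}\bigr]_{2r}^{\frac{n+2}n}+C\bigl[\tilde g^2\bigr]_{2r},\qquad \tilde g=\sum_e|g_e|\mathbf 1_{B_1(e)},
$$
for $r\ge C$. For smaller balls this holds because $\nabla Ih$ is constant on simplices. Gehring's lemma \cite[Ch.~V, Proposition 1.1]{Gi} now gives
$$
\bigl[|\nabla Ih|^{p'}\bigr]_r^{1/p'}\le C\bigl[|\nabla Ih|^2\bigr]_{2r}^{1/2}+C\bigl[\tilde g^{p'}\bigr]_{2r}^{1/p'}
$$
for $p'>2$ close to $2$. Letting $r\to\infty$, we see that $\Pi_0$ is bounded in $\ell_{p'}$, and by duality in $\ell_p$. In the general case we put $\Pi=(1+\Pi_0(\mathbb A-\mathbb A_0))^{-1}\Pi_0$. By the Sobolev inequality we can normalize $h$ so that $\|h\|_{p^*}\le C\|g\|_p$, where $p^*=\frac{np}{n-p}$.

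Let $g$ be supported in $B_r$, let $d\ge C$, and put $\E(r)=\|\D h\|_{2,B_r^c}$. Test the equation with $\chi^2h$, where $\chi$ grows from $0$ to $1$ in the middle third of the shell $B_{r+d}\setminus B_r$. By (\ref{eq:id}), (\ref{eq:Korn}) and the decay of the kernel of $\W$,
\begin{equation}\label{eq:Cacc}
\E(r+d)\le\frac Cd\|h\|_{2,B_{r+3d/4}\setminus B_{r+d/4}}+C\eta\,\E(r)+C\eta\,d^{-2n}\|g\|_2.
\end{equation}
For $d=r$, H\"older's inequality bounds the first term by $Cr^{-2\beta}\|g\|_p$. This proves (\ref{eq:L1}). If $g$ is supported on one edge, iteration over dyadic radii gives $\E(r)\le Cr^{-2\beta}|g|$, and (\ref{eq:L2}) follows.

To prove (\ref{eq:L3}), divide $B_{2R}\setminus B_R$ into $k\le\sqrt R$ shells of width $d=R/k$. Take a grid of cubes with side $\gamma d$, and require $Ih$ to have zero mean on every cube meeting $B_{2R}$. This imposes at most $Ck^n$ linear conditions on $g$. For a small fixed $\gamma$, the Poincar\'e inequality bounds the first term in (\ref{eq:Cacc}) by $\frac14\E(r)$. Hence
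$$
\E(2R)\le C(2^{-k}+R^{-n})\|g\|_2.
$$
So all but $Ck^n$ singular values of $\mathbf 1_{B_{2R}^c}\Pi\mathbf 1_{B_R}$ are at most $C(2^{-k}+R^{-n})$. The rank is at most $CR^n$, and therefore the sum of their squares is bounded. \hfill$\square$
\medskip

A {\it state} is a triple $(\xi,m,\tau)$, bounded by $L$ and with integer $m$, which satisfies (\ref{eq:bal}). Its {\it defect} is
$$
\rho=\B\xi-m+N(\xi,m)-\tau.
$$
We need a state with zero defect. The next lemma removes most of a piece $r$ of the defect, spread over a ball of any size, by changing a bounded number of integers.

\begin{lemma}[on local rounding]\label{l:step}
There is an integer $J$ with the following property. For every $\delta>0$ there is $\nu>0$ such that the following holds for $A\ge A_0(\delta)$ and $L\ge L_0(\delta,A)$.

Consider a state bounded by $L/2$, a set $\mathcal S$ of at most $\nu R^n$ edges, and a function $r:E\to\R$ supported in $B_R$ with $\|r\|_2\le AR^{-n/2}$. Then there is a state $(\xi+h',m+\mu,\tau+\tau')$ whose defect $\rho'$ satisfies
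\begin{equation}\label{eq:gain}
\|\rho'-(\rho-r)\|_2\le\delta AR^{-n/2}.
\end{equation}
Here $\operatorname{supp}\mu\subset B_R\setminus\mathcal S$ and $\|\mu\|_1\le CA$. The functions $h'$, $\tau'$ vanish outside $B_{2^JR}$, and
\begin{equation}\label{eq:incr}
|h'|,\ |\mu|,\ |\tau'|\le C(A)\,w^{-1/2},\qquad w=\min\{R,\,1+\operatorname{dist}(\cdot,\operatorname{supp}\mu)\}^\beta.
\end{equation}
\end{lemma}

{\bf Proof.} Fix an integer $i_0$ with $2^{i_0}\beta\ge n/2$ and put $J=2i_0+6$. Constants $C(A)$ may also depend on $\nu$. Constants $C$ depend on neither $A$ nor $\nu$.

For given $h$ and $\mu$ put $\tau_1=\B h-\mu+r+\delta N$. The triple $(\xi+h,m+\mu,\tau+\tau_1)$ has defect $\rho-r$. It satisfies (\ref{eq:bal}) if
\begin{equation}\label{eq:h}
\D h=\Pi\bigl(\varkappa b\,(\mu-r)-\mathcal N\bigr),
\end{equation}
where $\Pi$ corresponds to the operator $\mathbb A$ below:
$$
\mathbb Ag=\varkappa b\,(\hat a\cdot g+N'g)+(\eps\varkappa\tau-L^{-1}c)\,g,\qquad
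\mathcal N=\varkappa b\,(\delta N-N'\D h)+\eps\varkappa\tau_1\D h.
$$
Notice that $\Pi$ does not depend on $\mu$. By (\ref{eq:N}),
\begin{equation}\label{eq:rem}
|\mathcal N|\le C\eta\,\W\bigl(|\D h|^2+|\mu|+r^2\bigr).
\end{equation}

{\it Step 1. The choice of $\mu$.} Put
$$
H_0(e)=\sum_{j=0}^J\mathbf 1_{B_{2^jR}}(e)\,\|\Pi(\cdot,e)\|_{2,B^c_{2^{j+1}R}},\qquad
(\mathsf KH)(e)=\sum_{e'}|\Pi(e',e)|^2\,(\W H)(e').
$$
By (\ref{eq:L3}), $\|H_0\|_2\le C$. The rows and columns of $\Pi$ are bounded in $\ell_2$, so the norm of $\mathsf K$ in $\ell_1$ and in $\ell_\infty$ is at most some $C_0$. The function $H=\sum_{i\ge0}(2C_0)^{-i}\mathsf K^iH_0$ therefore satisfies
$$
H_0\le H\le C,\qquad \|H\|_1\le CR^{n/2},\qquad \mathsf KH\le2C_0H.
$$

Write $r=r_1+r_2$, where $r_2$ is the restriction of $r$ to $\mathcal S\cup\{|r|>\nu^{-1/2}AR^{-n}\}$. This set has at most $2\nu R^n$ elements. By (\ref{eq:L1}) and H\"older's inequality,
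\begin{equation}\label{eq:r2}
\|\Pi(\varkappa b\,r_2)\|_{2,B^c_{2R}}\le C(\nu^{2\beta/n}+\eta)AR^{-n/2}.
\end{equation}
Round each $r_1(e)$ up or down to an integer $\mu_e$, independently at random, so that $\mathbb E\mu_e=r_1(e)$. Then
$$
\operatorname{Var}\mu_e\le\mathbb E|\mu_e|=|r_1(e)|\le\nu^{-1/2}AR^{-n}.
$$
By (\ref{eq:L3}) and Markov's inequality, some outcome satisfies $\|\mu\|_1\le CA$ and
\begin{equation}\label{eq:mu}
\|\Pi(\varkappa b(\mu-r_1))\|_{2,B^c_{2R}}\le C\nu^{-1/4}A^{1/2}R^{-n/2},\qquad
\langle|\mu|,\W H\rangle\le C(A)R^{-n/2}.
\end{equation}
We fix this $\mu$.

{\it Step 2. The solution of {\rm(\ref{eq:h})}.} On the ball $\|\D h\|_p\le CA$, the map $\D h\mapsto\mathcal N$ has size and Lipschitz constant at most $C(A)\eta$ in $\ell_p$. So (\ref{eq:h}) has a solution in this ball, and $\|h\|_\infty\le CA$. Write
$$
\D h=\Pi g-\Pi(\varkappa br),\qquad g=\varkappa b\mu-\mathcal N.
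$$
By (\ref{eq:rem}), $\|g\|_1\le CA$. Since $w(e')\le w(e)(1+|e-e'|)^\beta$, the estimates (\ref{eq:L2}) and (\ref{eq:rem}) give
$$
\|w\D h\|_2\le C\|wg\|_1+CR^\beta\|r\|_2\le C(A)+C(A)\eta\|w\D h\|_2.
$$
The left-hand side is finite, and hence
\begin{equation}\label{eq:w}
\|w\D h\|_2\le C(A).
\end{equation}

By the Cauchy inequality, $|\Pi g|^2\le\|g\|_1\sum_e|\Pi(\cdot,e)|^2|g_e|$. Therefore
$$
\langle|\D h|^2,\W H\rangle\le C(A)\bigl(\langle|g|,\mathsf KH\rangle+R^{-n}\bigr)\le C(A)\bigl(\langle|\mathcal N|,H\rangle+R^{-n/2}\bigr).
$$
We substitute this into (\ref{eq:rem}), use (\ref{eq:mu}) and absorb the term with $\mathcal N$. This yields
\begin{equation}\label{eq:NH}
\langle|\mathcal N|,H\rangle\le C(A)\eta R^{-n/2}.
\end{equation}

{\it Step 3. The far field of $h$.} Put $\E_j=\|\D h\|_{2,B^c_{2^jR}}$. To estimate $\E_{j+2}$, split $\mathcal N$ in (\ref{eq:h}) into its parts inside and outside $B_{2^{j+1}R}$. The first contributes at most $\langle|\mathcal N|,H_0\rangle$. By (\ref{eq:rem}), the $\ell_1$-norm of the second is at most $C\eta\E_j^2+C(A)\eta R^{-n}$. Together with (\ref{eq:r2}), (\ref{eq:mu}) and (\ref{eq:NH}), this gives for $1\le j<J$
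$$
\E_{j+2}\le A_1R^{-n/2}+C\eta\,\E_j^2,\qquad A_1=C\nu^{-1/4}A^{1/2}+C\nu^{2\beta/n}A+C(A)\eta.
$$
By (\ref{eq:w}), $\E_1\le C(A)R^{-\beta}$. Each step doubles the exponent until it reaches $n/2$, so $\E_{2i_0+1}\le C(A)R^{-n/2}$. One more step gives, for large $L$,
\begin{equation}\label{eq:far}
\E_{J-3}\le2A_1R^{-n/2}.
\end{equation}

{\it Step 4. The cutoff.} Let $\chi$ be a cutoff function equal to $1$ in $B_{2^{J-2}R}$ and to $0$ outside $B_{2^{J-1}R}$. Let $\bar h$ be the mean of $h$ over the shell between these balls. Put $h'=\chi(h-\bar h)$. By (\ref{eq:far}), the Poincar\'e inequality in the shell and (\ref{eq:N}),
\begin{equation}\label{eq:cut}
\|\D(h'-h)\|_2+\|\chi\tau_1-\tau_1\|_2\le CA_1R^{-n/2}.
\end{equation}
Let $\mathcal F$ be the left-hand side of (\ref{eq:bal}) for $(\xi+h',\tau+\chi\tau_1)$. It is supported in $B_{2^{J-1}R+C}$. By (\ref{eq:cut}), $\mathcal F=\D^*f$ with $\|f\|_2\le CA_1R^{-n/2}$.

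Moreover, $\mathcal F$ annihilates rigid motions of the new vertices $v^{\xi+h'}$. Indeed, $\mathcal F$ is a multiple of $\D^*(\tilde t\,\tilde b)$, where $\tilde t$ is scalar and $\tilde b=b+\eps\D h'$. Test it with a rigid motion $\sigma$ cut off far away. Where the cutoff equals $1$, we have $\tilde b_e\cdot\D_e\sigma=0$. The remaining terms are the same as for the original state, and so they sum to zero.

Korn's inequality modulo rigid motions in a ball now gives, for every $\varphi:V\to\R^n$,
$$
|\langle\mathcal F,\varphi\rangle|\le C\|f\|_2\,\|\tilde b\cdot\D\varphi\|_{2,B_{2^JR}}.
$$
Hence $\D^*(\varkappa\tau_2\tilde b)=-\mathcal F$ for some $\tau_2$ supported in $B_{2^JR}$ with $\|\tau_2\|_2\le C\|f\|_2$. We take $\tau_2$ of least norm and put $\tau'=\chi\tau_1+\tau_2$. This is the new state.

By (\ref{eq:cut}) and (\ref{eq:N}), the left-hand side of (\ref{eq:gain}) is at most $CA_1R^{-n/2}$. We obtain $CA_1\le\delta A$ by choosing first $\nu$, then $A$, and then $L$.

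The bounds (\ref{eq:incr}) for $\mu$ and $\tau'$ follow from (\ref{eq:w}) and the bounds on $r$ and $\tau_2$. For $v\in B_{2^{J-1}R}$, the Riesz potential estimate for $Ih$ and (\ref{eq:w}) give
$$
|h_v-\bar h|\le C\sum_{e\in B_{2^JR}}\frac{|\D_eh|}{(1+|e-v|)^{n-1}}
\le C(A)\Bigl(\sum_{e\in B_{2^JR}}\frac{w(e)^{-2}}{(1+|e-v|)^n}\Bigr)^{1/2};
$$
here we used $n\ge2$. Now $w(e)^{-2}\le R^{-2\beta}+\sum_{e'\in\operatorname{supp}\mu}(1+|e-e'|)^{-2\beta}$. Thus the last sum is at most $C(A)w(v)^{-2}\log(2w(v))$, and (\ref{eq:incr}) follows. \hfill$\square$

\begin{theorem}[\bf Rounding Theorem]\label{t:round}
For large $L$ there is an equivariant state with zero defect and $|\xi|,|m|,|\tau|\le C$.
\end{theorem}

{\bf Proof.} Put $R_j=2^jR_0$ and $A=CR_0^n$. We construct states with defects $\rho_j$ such that
\begin{equation}\label{eq:ind}
\|\rho_j\|_{2,B_{R_j}(x)}\le AR_j^{-n/2}\qquad\mbox{for all }x\in\R^n.
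\end{equation}
The zero state satisfies this for $j=0$, since $|N(0,0)|\le1$.

Given the $j$-th state, take a maximal $R_j/2$-separated subset of $V$. Split $\rho_j$ into its restrictions to disjoint sets lying in the balls of radius $R_j$ about these points. Color the points in $C$ colors so that points of one color are more than $2^{J+3}R_j$ apart. We treat the colors in turn. For each color we apply Lemma \ref{l:step} to the current state and to each piece of that color, and add all the increments.

Their supports are far apart, so (\ref{eq:bal}) is preserved. In each ball of radius $2^{J+1}R_j$ about a point of this color, the other increments affect the defect by at most $C(A)\eta R_j^{-n}$ pointwise, by (\ref{eq:N}). The same bound holds for the whole change outside these balls. After all colors have been treated, (\ref{eq:gain}) gives
$$
\|\rho_{j+1}\|_{2,B_{2R_j}(x)}\le\bigl(C\delta A+C(A)\eta\bigr)R_j^{-n/2}.
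$$
We fix $\delta$ with $C\delta\le2^{-1-n/2}$, then $\nu$, and then $R_0$. For large $L$ we obtain (\ref{eq:ind}) for $j+1$.

It remains to keep the states bounded. Let $X_j$ be the set of edges where $m$ is changed at stage $j$. It has at most $CA$ elements in any ball of radius $R_j$. At stage $j$ we take for $\mathcal S$ the edges of the ball that lie within distance $R_i^{1/2}$ of $X_i$ for some $i$ with $j_0\le i<j$. There are at most
$$
CAR_j^n\sum_{i\ge j_0}R_i^{-n/2}\le\nu R_j^n
$$
of them, if $j_0=j_0(A,\nu)$ is large.

Fix a vertex or an edge, and let $d_j$ be its distance from $X_j$. By (\ref{eq:incr}), the increments at this place have absolute values with sum at most
$$
C(A)\sum_j\min\{R_j,1+d_j\}^{-\beta/2}.
$$
The terms with $j<j_0$ or $d_j\ge\frac12R_j^{1/2}$ have bounded sum. Let $i_1<i_2<\dots$ be the other indices. By the choice of $\mathcal S$, $d_{i_{k+1}}\ge\frac12R_{i_k}^{1/2}$, so these terms also have bounded sum.

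This bound applies after every finite number of steps and does not depend on $L$. So for large $L$ all states are bounded by $L/2$, and the induction continues. The states converge pointwise, and each $m_e$ is eventually constant. By (\ref{eq:N}) and (\ref{eq:ind}), the limit is a state with zero defect. \hfill$\square$

\section{Positive aperiodic solutions}\label{S:sol}

\subsection{Recording a set in a solution}

\begin{theorem}\label{t:code}
For every positive integer $l$ there are constants $\Lambda$ and $C_*$, depending only on $n$, $q$, $l$, with the following property. Consider a free Borel action of $\Gamma$ on $\Theta$ and an equivariant $\Lambda$-separated set $X_\theta\subset\R^n$, whose points carry labels from $\{1,\dots,l\}$.

Then there is an equivariant family of classical solutions $u_\theta$ of {\rm(\ref{eq:main})} with $C_*^{-1}\le u_\theta\le C_*$. If $u_\theta=u_{\theta'}$, then every point of $X_\theta$ is within $\Lambda/100$ of a point of $X_{\theta'}$ with the same label.
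\end{theorem}

{\bf Proof.} Fix $L$ so large that Lemma \ref{l:red} and Theorem \ref{t:round} hold with labels $l_v\le l+1$. Let $\Lambda$ be a large multiple of $L^{20}$. If $x\in X_\theta$ has label $i$, give the label $i+1$ to a vertex $v$ for which $L^{20}v$ is nearest to $x$. Give the label $1$ to all other vertices. Theorem \ref{t:round} and Lemma \ref{l:red} produce a solution $u_\theta$. The two-sided bound follows from (\ref{eq:LS}).

By (\ref{eq:LS}) again, $u_\theta$ determines the spikes up to $o(1)$, and so it determines the bonds. The rings are exactly the cycles of bonds of length less than $L^{11}$, and their lengths determine $l_v$. The rings with $l_v>1$ therefore give the labels of the points of $X_\theta$, and give their positions up to $CL^{20}$. \hfill$\square$

\begin{rem}\rm
Taking $\Theta=\Gamma=\R^n$ and $X_\theta=X+\theta$, we see that every $\Lambda$-separated set $X$ is recorded in a positive solution.
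\end{rem}

\subsection{Quasicrystals}

Let $\mathcal M$ be a dense finitely generated subgroup of $\R^n$, invariant under a finite group $G\subset O(n)$. Its characters form a torus $\mathbb T$, written additively, on which $G$ acts. The formula $\iota(x)(k)=e^{ik\cdot x}$ defines an injective homomorphism $\iota:\R^n\to\mathbb T$ with dense image.

\begin{theorem}\label{t:quasi}
There is a $G$-invariant Borel function $U$ on $\mathbb T$, with $C_*^{-1}\le U\le C_*$, such that
$$
u_\theta(x)=U(\theta+\iota(x))
$$
is a classical solution of {\rm(\ref{eq:main})} for almost every $\theta$. The set $\{k:\widehat U(k)\ne0\}$ generates $\mathcal M$, and $\widehat U(gk)=\widehat U(k)$ for $g\in G$. For almost every $\theta$,
\begin{equation}\label{eq:Bes}
u_\theta(x)=\sum_{k\in\mathcal M}\widehat U(k)\,\theta(k)\,e^{ik\cdot x}
\end{equation}
in the Besicovitch seminorm $\limsup_{R\to\infty}\bigl(|B_R|^{-1}\int_{B_R}|\cdot|^2\bigr)^{1/2}$.
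\end{theorem}

{\bf Proof.} Let $x\in\R^n$ act on $\mathbb T$ by $\theta\mapsto\theta-\iota(x)$. Together with $G$, this gives an action of $\Gamma$. For $g\in G$, $g\ne1$, the set $\{\theta:g\theta-\theta\in\iota(\R^n)\}$ is a Borel subgroup of $\mathbb T$. It is proper, because the nontrivial torus $(g-1)\mathbb T$ has torsion and $\iota(\R^n)$ has none. Since $\mathbb T$ is connected, this subgroup has measure zero. So $\Gamma$ acts freely on an invariant Borel set $\Theta$ of full measure.

Split the Lie algebra of $\mathbb T$ into $\R^n$ and a $G$-invariant complement. Take $\Lambda$ from Theorem \ref{t:code} with $l=1$. Choose a $G$-invariant ball $D$ about $0$ in the complement, so small that the exponential map is injective on $4\mathcal B$, where $\mathcal B=B_\Lambda\times D$. The set
$$
X_\theta=\{x:\ \theta+\iota(x)\in\exp D\}
$$
is equivariant and $\Lambda$-separated. It is nonempty because $\iota$ has dense image. Take $u_\theta$ from Theorem \ref{t:code} and put $U(\theta)=u_\theta(0)$ on $\Theta$ and $U=1$ elsewhere. By equivariance, $U$ is $G$-invariant and $u_\theta(x)=U(\theta+\iota(x))$. The ergodic theorem, applied to the remainders of the Fourier series of $U$, gives (\ref{eq:Bes}).

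Let $\mathcal P$ be the group of $\omega\in\mathbb T$ such that $U(\cdot+\omega)=U$ almost everywhere. If $\omega\in\mathcal P$, then $u_{\theta+\omega}=u_\theta$ for almost every $\theta$. So there are points $x\in X_\theta$ and $x'\in X_{\theta+\omega}$ with $|x-x'|<\Lambda$. This gives $\omega=\exp z$ with $z\in2\mathcal B$. Since $2\omega\in\mathcal P$, injectivity on $4\mathcal B$ gives $2z\in2\mathcal B$. Repeating this, we get $z=0$. Thus $\mathcal P$ is trivial, which means that the support of $\widehat U$ generates $\mathcal M$. \hfill$\square$

\begin{rem}\rm
Every finite $G\subset O(n)$ preserves such a module: take the group generated by the orbits of the generators of any dense finitely generated subgroup. For example, $\Z[e^{2\pi i/5}]$ gives decagonal quasicrystals in $\R^2$, and the vertices of an icosahedron generate a module giving icosahedral quasicrystals in $\R^3$. As for Penrose tilings, quasi-periodicity is understood in the mean. We do not claim almost periodicity in the sense of Bohr.
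\end{rem}

\subsection{Universality}

Let $\mathfrak S$ be the set of bounded positive solutions of (\ref{eq:main}), with the topology of locally uniform convergence and the action of translations.

\begin{theorem}\label{t:univ}
There is $h_0=h_0(n,q)>0$ with the following property. Every free ergodic measure preserving action of $\R^n$ on a standard probability space, with entropy $h<h_0$, is isomorphic to the action of translations on $\mathfrak S$ with some invariant probability measure.
\end{theorem}

{\bf Proof.} Apply Lemma \ref{l:Katok}, with $\Lambda$ to be fixed in a moment. Partition $\Sigma$ into finitely many sets on which the vectors $\varrho(k,\cdot)$, $|k|=1$, vary by less than $\Lambda/100$. Call this partition $\mathcal P_0$. Its cardinality has a bound $l_0$ depending only on $n$. We take $\Lambda$ from Theorem \ref{t:code} with $l=2l_0$.

Put $X_\theta=\{x:(-x)\theta\in\Sigma\}$. This set is equivariant and $\Lambda$-separated, and $S$ makes it a copy of the grid $\Z^n$. The positions of its points up to $\Lambda/100$, together with their $\mathcal P_0$-labels, determine the neighbor of each point in every coordinate direction.

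We first estimate the entropy of $S$. Let $\mathcal P$ be a finite partition of $\Sigma$ refining $\mathcal P_0$. Let $\mathcal P'$ be the partition of $\Theta$ that records whether $X_\theta$ meets $[0,1)^n$ and, if so, the $\mathcal P$-label of that point. This event has probability at least $\gamma\Lambda^{-n}$, by the ergodic theorem and the upper bound on $\varrho$. Conditioned on it, the corresponding point of $\Sigma$ has the $S$-invariant distribution. Its $\mathcal P$-name on a cube of side $k$ is determined by the $\mathcal P'$-name of $\theta$ on a cube of side $C\Lambda k$. The Shannon entropy conditioned on an event is at most the full entropy divided by the probability of the event. Hence $S$ has entropy at most $C\Lambda^{2n}h$.

Choose $h_0$ so that $C\Lambda^{2n}h_0\le\log2$. Lemma \ref{l:Krieger} gives a generator $\mathcal P_1$ of $S$ with two elements. After removal of an invariant null set, $\mathcal P_1$-names separate the points of $\Sigma$. Label $X_\theta$ by $\mathcal P_0\vee\mathcal P_1$ and take $u_\theta$ from Theorem \ref{t:code}.

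Suppose that $u_\theta=u_{\theta'}$. Then the labelled grids $X_\theta$ and $X_{\theta'}$ match. Corresponding points have the same $\mathcal P_1$-name, so they represent the same point of $\Sigma$. Therefore $\theta'=z\theta$ with $|z|\le\Lambda/100$. By equivariance, $u_{(jz)\theta}=u_\theta$ for all integers $j$. The same argument and freeness give $|jz|\le\Lambda/100$, and thus $z=0$.

So $\theta\mapsto u_\theta$ is an equivariant Borel injection. It is the required isomorphism when $\mathfrak S$ is given the image measure. \hfill$\square$

\begin{rem}\rm
After a dilation of the acting group, Theorem \ref{t:univ} applies to every free ergodic action of finite entropy. All the measures obtained live on the compact set $\{u\in\mathfrak S:C_*^{-1}\le u\le C_*\}$. By the variational principle, this set has positive topological entropy.
\end{rem}

\section*{Appendix}

\subsubsection*{Proof of Lemma \ref{l:net}}

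{\it General position.} A separated set can be put into uniformly general position, up to any fixed range, by an arbitrarily small perturbation. Indeed, color it in finitely many colors so that points of one color are far apart, and treat the colors in turn. Move each point away from the proper affine hulls and the circumscribed spheres determined by nearby points already treated. There are boundedly many of these, so a fixed positive distance from all of them can be kept.

Apply this to the set from Subsection \ref{ss:equiv}, and call the result $V_0$. By compactness, its Delaunay simplices and the faces of its Voronoi cells are uniformly nondegenerate. Let $c^0_{vw}$ be the area of the common Voronoi facet of $v$ and $w$, divided by $|w-v|$. These weights are balanced, since the normal integrates to zero over the boundary of a cell.
\medskip

{\it The case $n=2$.} We first construct a set whose Delaunay angles exceed $\frac\pi6$ uniformly. We use farthest point insertion, as in \cite{Ch}, with a gap argument to make the inequality strict.

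For a small perturbation, the edges of the Voronoi graph of $V_0$ meet at angles greater than $59^\circ$. Dilate this graph by a large constant and subdivide its edges into segments with lengths in $[1,1.01]$. The subdivision points are $0.98$-separated.

In each face $\mathcal F$ separately, successively insert a point of $\mathcal F$ farthest from the subdivision points and from the points already inserted there. Only boundedly many insertion distances exceed $0.9$. So some interval $(r_{\mathcal F},r_{\mathcal F}+\gamma)\subset(0.9,0.95)$ contains none of them. Keep the points inserted at distance at least $r_{\mathcal F}+\gamma$. Every point of $\mathcal F$ is then within $r_{\mathcal F}$ of the resulting set $V$.

A point at distance at least $0.89$ from all subdivision points is at distance more than $0.7$ from the graph. In particular, $V$ is $0.9$-separated. Consider a Delaunay triangle with circumcenter in $\mathcal F$ and circumradius $r\le r_{\mathcal F}$. If $r\le0.89$, its sides are at least $r+0.01$. Otherwise none of its vertices was inserted in another face, so its sides are at least $r_{\mathcal F}+\gamma$. The same estimates, with a smaller margin, hold after we put $V$ into general position. Thus all angles lie in a compact subinterval of $(\frac\pi6,\frac{2\pi}3)$.

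Take the Delaunay edges of $V$ with the weights $c^0$. Let $v=0$ have neighbors $a_1,\dots,a_k$ in counterclockwise order. Let $o_i$ be the circumcenter of $(0,a_i,a_{i+1})$, and let $\mathsf J$ be the rotation by $\frac\pi2$. Put
$$
y_i=a_i/|a_i|^2,\qquad T_i=\mathsf Jo_i.
$$
Then $T_i-T_{i-1}=-f_i$. Since $o_i\cdot y_i=o_i\cdot y_{i+1}=\frac12$, the vector $T_i$ is a positive multiple of $y_{i+1}-y_i$. The triangles $(0,y_i,y_{i+1})$ and $(0,a_{i+1},a_i)$ are similar. So the three angles at $y_i$ are $\pi-\phi$, $\pi-\phi'$ and $\phi+\phi'$, where $\phi$, $\phi'$ are the Delaunay angles opposite to $[0,a_i]$. They lie in a compact subinterval of $(\frac\pi3,\pi)$. The polygon is star-shaped and the rays are radial, so there are no extra intersections.
\medskip

{\it The case $n\ge3$.} We add many long edges, to make the forces at each vertex almost isotropic. Let $d$ be large. In this argument the constants in $O(1)$ do not depend on $d$. By a much smaller second perturbation of $V_0$, obtain $V$ in which any four points within distance $10d$ are uniformly affinely independent. Then segments of length at most $2d$ with ends in $V$ meet only at common ends.

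Let $\varphi_v$ be the piecewise affine basis functions of the Delaunay triangulation, and put
$$
c^1_{vw}=\frac1{|B_d|}\iint\limits_{|x-x'|<d}\varphi_v(x)\varphi_w(x')\,dx\,dx'-\int\varphi_v\varphi_w\,dx.
$$
Since $\sum_w\varphi_w(x)(w-v)=x-v$, these weights are balanced. They are nonnegative off the triangulation.

For any pair, $(w-v)\cdot(h_w-h_v)$ is an integral of the symmetric part of $\nabla Ih$ along $[v,w]$. It is therefore a linear combination of the values of $\B h$ on nearby edges of the triangulation. So the weight of a pair can be transferred to these edges without affecting the balance. We do this for all pairs off the triangulation whose weight is below a small threshold depending on $d$. The weights on the triangulation remain $O(1)$. Adding $Cc^0$, with $C$ independent of $d$, makes them positive. This defines $E$ and $c$.

To construct the ring at $v$, choose a two-dimensional plane on which the projections $\bar f_i$ of the forces are uniformly pairwise independent. Order them by their polar angles $\phi_i$. Let $\mathbf e(\phi)$ be the unit vector with angle $\phi$, and let $\mathsf J$ be the rotation by $\frac\pi2$ in this plane. For $C\le|w-v|\le d-C$ we have $c_{vw}=|B_d|^{-1}\int\varphi_v\int\varphi_w$. Comparing a Riemann sum with the integral, we obtain for all $\phi\in[0,2\pi]$
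$$
\sum_{\phi_i\le\phi}f_i=r\bigl(\mathsf J\mathbf e(0)-\mathsf J\mathbf e(\phi)\bigr)+O(1),\qquad r\asymp d.
$$
In particular, consecutive angles differ by $O(1/d)$. With $T^\perp$ orthogonal to the plane, put
$$
T_i=r\mathsf J\mathbf e(0)+T^\perp-\sum_{j\le i}f_j=r\mathsf J\mathbf e(\phi_i)+T^\perp+O(1),\qquad
\bar y_i=\frac{\bar f_i}{\bar f_i\wedge\bar T_i}.
$$
The denominators are positive, and $\bar y_i\wedge\bar T_i=\bar y_{i+1}\wedge\bar T_i=1$. Hence $\bar y_{i+1}-\bar y_i=s_i\bar T_i$, where $s_i=\bar y_i\wedge\bar y_{i+1}>0$.

Choose $T^\perp$ so that $\sum s_iT_i=0$; then $T^\perp=O(1)$. Define the lifts $y_i$ of $\bar y_i$ by $y_1=\bar y_1$ and $y_{i+1}-y_i=s_iT_i$. For large fixed $d$, the angles at $y_i$ are close to $\frac\pi2$, $\frac\pi2$ and $\pi$. The last is uniformly less than $\pi$, because $|f_i|$ is bounded below. The projection is a star-shaped polygon with radial rays, so there are no extra intersections. \hfill$\square$

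\subsubsection*{Proof of Lemma \ref{l:LS}}

Define a smooth partition of unity by
$$
\chi_i=\frac{\pi_i}{\sum_j\pi_j},\qquad \pi_i(x)=\prod_{j\ne i}\zeta\bigl(|x-z_i|-|x-z_j|\bigr).
$$
Then $\chi_i=1$ in $B_1(z_i)$, and $|x-z_i|\le\operatorname{dist}(x,Z)+1$ on the support of $\chi_i$. The derivatives of $\chi_i$ in $x$ and in $Z$ are bounded by powers of $2+|x-z_i|$.

Put $\gamma_0=\frac12\min\{1,q-2\}$. By nondegeneracy and the Fredholm alternative, for $|f|\le Q_i^{1+\gamma_0}$ the problem
$$
-\Delta\phi+\phi-(q-1)Q_i^{q-2}\phi=f+\lambda\cdot\Psi_i,\qquad \int\phi\,\Psi_i\,dx=0
$$
has a unique solution $(\phi,\lambda)\in H^2(\R^n)\times\R^n$. A barrier argument gives $|\phi|\le CQ_i^{1-\gamma_0}$. Convolution with $K$ improves this to $|\phi|+|\nabla\phi|\le CQ_i$, and $|\lambda|\le C$. In these weighted norms the solution operator depends smoothly on $z_i$, since the coefficients do.

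We seek $u=\sum u_i$, where $u_i=Q_i+\phi_i$, $\int\phi_i\Psi_i\,dx=0$ and
\begin{equation}\label{eq:sys}
-\Delta u_i+u_i-u_i^{q-1}=\chi_i\Bigl(u^{q-1}-\sum_ju_j^{q-1}\Bigr)+\lambda_i\cdot\Psi_i.
\end{equation}
The sum of these equations is the equation in (\ref{eq:LS}). Put $W=\sum Q_j$ and assume $|\phi_j|\le\frac12Q_j$. The bracket in (\ref{eq:sys}) is bounded by $CW^{q-2}\sum_{j\ne i}Q_j$. So are its differentials of each fixed order along variations of the $u_j$ of size $O(Q_j)$.

On the support of $\chi_i$ we have
$$
W\le C(1+|x-z_i|)^CQ_i,\qquad Q_j\le C\min\{Q_i,\,e^{-|z_i-z_j|/2}\}.
$$
Therefore, on this set, for any fixed $k$,
\begin{equation}\label{eq:coup}
(1+|x-z_i|)^k\,W^{q-2}Q_j\le C(k)\,e^{-\gamma|z_i-z_j|}\,Q_i^{1+\gamma_0}.
\end{equation}
Thus the coupling in (\ref{eq:sys}) is $O(e^{-\gamma L})$ together with its derivatives in $\phi$ and $Z$. We apply the contraction principle and the implicit function theorem in the norm $\sup_i\sup_x(|\phi_i|+|\nabla\phi_i|)/Q_i$. They give a solution $\phi$ which is $O(e^{-\gamma L})$ together with three derivatives in $Z$.

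The estimate (\ref{eq:coup}) also bounds the effect on the $i$-th equation of changing or deleting the spike $z_j$. Hence the contraction estimate persists in norms with a small exponential weight in the index $i$. If two admissible sets coincide in $B_r(z_i)$, their functions $\phi_i$ therefore differ in norm by at most $Ce^{-\gamma r}$.

Next, consider the symmetric stress tensor
$$
\mathcal T=\nabla u\otimes\nabla u-\Bigl(\frac{|\nabla u|^2+u^2}2-\frac{u^q}q\Bigr)\mathrm{Id},\qquad
\operatorname{div}\mathcal T=-\sum_i(\lambda_i\cdot\Psi_i)\nabla u.
$$
Put
$$
P_{ij}(\sigma)=C_L\int\sigma\cdot\mathcal T\,(\chi_j\nabla\chi_i-\chi_i\nabla\chi_j)\,dx,\qquad C_L=\frac1{\alpha^2|K'(L)|}.
$$
Summation in $j$ and integration by parts give the first formula in (\ref{eq:P}), because $\nabla\sigma$ is skew-symmetric.

On the support of the integrand, $\operatorname{dist}(x,Z)\ge\frac12|z_i-z_j|-1$. Also $|\mathcal T|\le L^Ce^{-2\operatorname{dist}(x,Z)}$. Thus $P_{ij}=O(e^{-\gamma L})$ unless $i\sim j$. For a bond, the same bound holds for the integral outside the ball of radius $L/10$ about its midpoint.

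All other spikes are at distance at least $0.86L$ from this midpoint. So inside the ball $\chi_i+\chi_j=1$, and $\chi_i$ equals the function $\chi$ constructed from the two points $z_i$, $z_j$ alone. On the support of $\nabla\chi$ in this ball,
$$
u=\alpha(K_i+K_j)+O\bigl(e^{-(\frac12+\gamma)L}\bigr),\qquad K_i=K(\cdot-z_i),
$$
and the same holds for the gradient. Up to $O(e^{-\gamma L})$, we may therefore replace $P_{ij}(\sigma)$ by
$$
C_L\alpha^2\int_{\R^n}\sigma\cdot\mathcal T_0(K_i+K_j)\nabla\chi\,dx,
$$
where $\mathcal T_0$ is the quadratic part of $\mathcal T$.

The tensor $\mathcal T_0(K_j)$ is divergence free on the support of $\chi$, and $\mathcal T_0(K_i)$ is divergence free on the support of $1-\chi$. Both contribute zero. The mixed term has divergence $-\delta_{z_i}\nabla K_j-\delta_{z_j}\nabla K_i$. It contributes
$$
C_L\alpha^2\,\nabla K_j(z_i)\cdot\sigma(z_i)=F(z_j-z_i)\cdot\sigma(z_i).
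$$
This proves the second formula in (\ref{eq:P}). Differentiating the integrands up to three times in $Z$ costs only powers of $L$, so the bounds on the derivatives of $\widetilde P_{ij}$ follow in the same way. Finally, $P_{ij}$ involves $u$ and $Z$ only within distance $CL^{20}$ of $z_i$. The last statement of the Lemma thus follows from the comparison of the functions $\phi_i$ above. \hfill$\square$

\begin{thebibliography}{99}\small

\bibitem{AMPW} W. Ao, M. Musso, F. Pacard, J. Wei, Solutions without any symmetry for semilinear elliptic problems, J. Funct. Anal. 270 (2016), 884--956.

\bibitem{BF} J. Beck, T. Fiala, ``Integer-making'' theorems, Discrete Appl. Math. 3 (1981), 1--8.

\bibitem{BIS} B. Braaksma, G. Iooss, L. Stolovitch, Proof of quasipatterns for the Swift--Hohenberg equation, Comm. Math. Phys. 353 (2017), 37--67.

\bibitem{Ch} L.P. Chew, Guaranteed-quality triangular meshes, Technical Report 89-983, Cornell University, 1989.

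\bibitem{CR} V. Coti Zelati, P.H. Rabinowitz, Homoclinic type solutions for a semilinear elliptic PDE on $\R^n$, Comm. Pure Appl. Math. 45 (1992), 1217--1269.

\bibitem{Da} E.N. Dancer, New solutions of equations on $\R^n$, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 30 (2001), 535--563.

\bibitem{DP} A.I. Danilenko, K.K. Park, Generators and Bernoullian factors for amenable actions and cocycles on their orbits, Ergodic Theory Dynam. Systems 22 (2002), 1715--1745.

\bibitem{Gi} M. Giaquinta, Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems, Princeton University Press, 1983.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$, Adv. Math. Suppl. Stud. 7A (1981), 369--402.

\bibitem{Ka} A. Katok, The special representation theorem for multi-dimensional group actions, Ast\'erisque 49 (1977), 117--140.

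\bibitem{Ke} A.S. Kechris, Countable sections for locally compact group actions, Ergodic Theory Dynam. Systems 12 (1992), 283--295.

\bibitem{KST} A.S. Kechris, S. Solecki, S. Todor\v cevi\'c, Borel chromatic numbers, Adv. Math. 141 (1999), 1--44.

\bibitem{Kw} M.K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{LNN} L.M. Lerman, P.E. Naryshkin, A.I. Nazarov, Abundance of entire solutions to nonlinear elliptic equations by the variational method, Nonlinear Anal. 190 (2020), 111590.

\bibitem{Ma} A. Malchiodi, Some new entire solutions of semilinear elliptic equations on $\R^n$, Adv. Math. 221 (2009), 1843--1909.

\bibitem{NSh} A.I. Nazarov, A.P. Shcheglova, Solutions with various structures for semilinear equations in $\R^n$ driven by fractional Laplacian, arXiv preprint, November 2021.

\bibitem{NT} W.-M. Ni, I. Takagi, Locating the peaks of least-energy solutions to a semilinear Neumann problem, Duke Math. J. 70 (1993), 247--281.

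\bibitem{PV} P. Pol\'a\v cik, D.A. Valdebenito, Existence of partially localized quasiperiodic solutions of homogeneous elliptic equations on $\R^{N+1}$, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 21 (2020), 771--800.

\bibitem{Sl1} K. Slutsky, Lebesgue orbit equivalence of multidimensional Borel flows, arXiv:1504.00958.

\bibitem{Sl2} K. Slutsky, Katok's special representation theorem for multidimensional Borel flows, arXiv:2302.11088.

\bibitem{TZ} D. Turaev, S. Zelik, Analytical proof of space-time chaos in Ginzburg--Landau equations, arXiv:1002.3406.

\bibitem{Wa} W.-M. Wang, Space quasi-periodic standing waves for nonlinear Schr\"odinger equations, Comm. Math. Phys. 378 (2020), 783--806.

\bibitem{We} J. Wei, Geometrization program of semilinear elliptic equations, AMS/IP Stud. Adv. Math. 51 (2012).

\bibitem{WY} J. Wei, W. Yang, Classification of positive solutions of the planar cubic Schr\"odinger equation decaying in one direction, arXiv:2612.16302.

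\bibitem{Ws} B. Weiss, Measurable entire functions, Ann. Numer. Math. 4 (1997), 599--605.

\end{thebibliography}

\end{document}
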